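\documentclass[11pt,twoside]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\SU}{\mathrm{SU}(2)}
\newcommand{\SO}{\mathrm{SO}(4)}

\begin{document}
\title{Minimal Klein Bottles in the Three-Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every immersion of the Klein bottle into the round three-sphere is regularly homotopic to a minimal one. In particular the standard Klein bottle, which is not regularly homotopic to any of Lawson's ruled examples, is realised by minimal surfaces. We determine which spectral genera occur in each regular homotopy class and obtain families of minimal Klein bottles of arbitrarily large dimension. Every standard minimal Klein bottle has area at least $10\pi$, which exceeds the area of Lawson's Klein bottle $\tau_{2,1}$.
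\end{abstract}
\maketitle

We construct minimal immersions of the Klein bottle into the round sphere $S^3$ in every regular homotopy class. We also determine, for each class, exactly which spectral genera such immersions can have.

Lawson \cite{Law70} immersed every closed surface other than the projective plane minimally into $S^3$. His Klein bottles are the ruled surfaces $\tau_{m,k}$, parameterised by
\[
(x,y)\mapsto(e^{imx}\cos y,\;e^{ikx}\sin y)
\]
with $m,k$ coprime and $mk$ even. To our knowledge these and their covers are the only minimal Klein bottles in $S^3$ which have been found. Up to reparameterisation and regular homotopy there are three immersed Klein bottles \cite{Pin85}. Two of them, which we call \emph{twisted}, are swept out by a figure eight and are mirror images of one another. The third is the \emph{standard} bottle of the familiar picture. All of Lawson's examples are twisted. This leaves two questions: whether there are any other minimal Klein bottles in $S^3$, and whether the standard bottle can be made minimal at all. The second belongs to the study of the Willmore energy on individual regular homotopy classes, begun by Kusner \cite{Kus89}. Kusner and Schmitt \cite{KS96} found a standard Klein bottle which is critical for this energy, but it comes from a minimal surface in $\R^3$ rather than in $S^3$.

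We answer both questions affirmatively (Theorem~\ref{thm:main}). The spectral genus $g$ of a minimal Klein bottle is always odd, and it is one precisely for Lawson's examples. Every odd $g\geq3$ occurs in every regular homotopy class, and does so in a family of dimension $(g-3)/2$ whose members have finite symmetry groups.

Minimal tori in $S^3$ are described by hyperelliptic spectral curves \cite{PS89,Hit90,Bob91}, and the difficulty in constructing them lies in transcendental period conditions. The work closest to ours is that of Carberry \cite{Car07}, who solved these conditions in every spectral genus, adapting the method of Ercolani, Kn\"orrer and Trubowitz \cite{EKT93}. As they do, we use curves with an additional involution, so that the period problem is shared between two quotient curves. They proceed by induction, adding branch points near the unit circle. We instead take all of the branch points to be real. The regular homotopy class is then read off from the parity of one period, which we are free to prescribe. Moreover both quotient curves are then of the type familiar from Hill's equation \cite{MO75}, and the gaps of the first lie in the bands of the second. This separates the zeros of the two relevant differentials, and it follows that the period map is everywhere a local diffeomorphism (Theorem~\ref{thm:periods}). The proof is an infinitesimal Whitham argument, of the kind used by Krichever and by Bikbaev and Kuksin \cite{BiK93} for the KdV equation; see also \cite{GS95}.

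Kusner \cite{Kus89} conjectured that $\tau_{2,1}$ has the least Willmore energy of all Klein bottles in $S^3$; see Bernstein and Ketover \cite{BeK26} for recent work. For minimal surfaces this energy is the area. We confirm the conjectured inequality for all standard minimal Klein bottles (Theorem~\ref{thm:area}), by passing to a more symmetric torus with the same spectral curve and finding a quintuple point on it or on its polar. Our argument does not decide the inequality for twisted minimal Klein bottles.

Section~\ref{sec:frames} expresses the closing conditions and the regular homotopy class in terms of frames. In Section~\ref{sec:genus} we derive the restrictions on the spectral genus. Section~\ref{sec:solutions} builds doubly periodic solutions of the Gauss equation from a polynomial, and Section~\ref{sec:periods} studies the period map. These are combined in Section~\ref{sec:existence} to prove the main theorem. The area estimate is the subject of Section~\ref{sec:area}.

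\section{Frames of minimal Klein bottles}\label{sec:frames}
In this section we fix notation and translate the geometric problem into conditions on a family of frames. We identify $\R^4$ with the real span of the matrices
\[
1,\qquad
\bi=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad
\bj=\begin{pmatrix}0&i\\i&0\end{pmatrix},\qquad
\bk=\begin{pmatrix}i&0\\0&-i\end{pmatrix},
\]
so that $S^3=\SU$. Given a real function $u$ of $z=x+iy$ and $\lambda\in\C^\ast$, put
\begin{equation}\label{eq:alpha}
\alpha_\lambda=\frac12\begin{pmatrix}
-u_z\,dz+u_{\bar z}\,d\bar z&e^{-u}dz+\lambda e^{u}d\bar z\\
-\lambda^{-1}e^{u}dz-e^{-u}d\bar z&u_z\,dz-u_{\bar z}\,d\bar z
\end{pmatrix}.
\end{equation}
The equation $d\alpha_\lambda+\alpha_\lambda\wedge\alpha_\lambda=0$ is equivalent to the sinh-Gordon equation
\begin{equation}\label{eq:sinh}
\Delta u+2\sinh 2u=0.
\end{equation}
By a \emph{solution} we mean a smooth, and hence real analytic, function $u:\C\to\R$ satisfying \eqref{eq:sinh}. Its \emph{frame} $F_\lambda$ is defined by $dF_\lambda=F_\lambda\alpha_\lambda$ and $F_\lambda(0)=1$. It is holomorphic in $\lambda\in\C^\ast$ and lies in $\SU$ for $|\lambda|=1$. We have
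\begin{equation}\label{eq:alphapm}
2\alpha_{\pm1}=(e^{-u}\pm e^u)\,\bi\,dx+(e^{-u}\mp e^u)\,\bj\,dy+(u_ydx-u_xdy)\,\bk .
\end{equation}
Consequently the maps $f=F_1F_{-1}^{-1}$ and $N=F_1\bk F_{-1}^{-1}$ satisfy
\begin{equation}\label{eq:df}
df=e^uF_1(\bi\,dx-\bj\,dy)F_{-1}^{-1},\qquad
dN=e^{-u}F_1(\bi\,dy-\bj\,dx)F_{-1}^{-1}.
\end{equation}
Thus $f$ and $N$ are conformal immersions into $S^3$, with metrics $e^{2u}|dz|^2$ and $e^{-2u}|dz|^2$. Each is a unit normal of the other and both have second fundamental form $-2\,dx\,dy$, so both are minimal.

For $a,b>0$ let $K=K_{a,b}$ be the quotient of $\C$ by the group generated by
\[
\tau(z)=\bar z+a\qquad\text{and}\qquad z\mapsto z+ib .
\]
We identify these Klein bottles with one another by rescaling $x$ and $y$, and call the loop $y\mapsto iy$, $0\leq y\leq b$, the \emph{meridian}.

\begin{lemma}\label{lem:closing}
The immersion $f$ defined by a solution $u$ descends to $K_{a,b}$ if and only if $u$ does and
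\begin{equation}\label{eq:closing}
F_1(a)=F_{-1}(a)\in\{\pm\bi\},\qquad F_1(ib)=F_{-1}(ib)\in\{\pm1\}.
\end{equation}
Up to reparameterisation and isometries of $S^3$, every minimal Klein bottle arises in this way.
\end{lemma}

\begin{proof}
If $f$ descends then so does $u$. Whenever $u\circ\tau=u$, we see from \eqref{eq:alpha} that $\tau^\ast\alpha_\lambda=\bi\,\alpha_{1/\lambda}\bi^{-1}$, so
\begin{equation}\label{eq:glide}
F_\lambda\circ\tau=F_\lambda(a)\,\bi\,F_{1/\lambda}\,\bi^{-1}.
\end{equation}
Hence if $u$ descends to $K$, then
\[
f\circ\tau=\big(F_1(a)\bi\big)f\big(F_{-1}(a)\bi\big)^{-1},\qquad
f(z+ib)=F_1(ib)f(z)F_{-1}(ib)^{-1}.
\]
The image of $f$ spans $\R^4$, as $f$ is not totally geodesic. The kernel of $\SU\times\SU\to\SO$ is $\pm(1,1)$, and the first claim follows.

Any minimal Klein bottle is conformal to some $K_{a,b}$. Its Hopf differential is holomorphic and doubly periodic, so on $\C$ the second fundamental form is $\operatorname{Re}(c\,dz^2)$ for a constant $c$. We have $c\neq0$ because $K$ does not cover a great sphere. Since $\tau$ reverses the unit normal, $c$ is imaginary. After rescaling $z$ and choosing the sign of the normal, the second fundamental form is $-2\,dx\,dy$. The Gauss equation is then \eqref{eq:sinh}, and Bonnet's theorem gives the second claim.
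\end{proof}

Now let $h:K\to S^3$ be any immersion. Orthonormalising $(h,h_x,h_y)$ along the meridian and completing to a positive basis gives a loop in $\SO$. We set $\varepsilon(h)=1$ if this loop is contractible and $\varepsilon(h)=-1$ if it is not. This sign is unchanged by regular homotopies and by isometries of $S^3$.

\begin{definition}
An immersion $h:K\to S^3$ is \emph{standard} if $\varepsilon(h)=-1$ and \emph{twisted} if $\varepsilon(h)=1$.
\end{definition}

The meridian of the familiar bottle is a round circle on a tube, along which the frame turns once, so this bottle is standard. Along a figure eight the frame has no net rotation.

\begin{lemma}\label{lem:class}
If $\varepsilon(h)=\varepsilon(\tilde h)$, then $\tilde h$ is regularly homotopic to $h$ or to its mirror image. For the immersion of Lemma~\ref{lem:closing} we have $\varepsilon(f)=F_1(ib)$.
\end{lemma}

\begin{proof}
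By Hirsch's theorem \cite{Hir59}, a surface has the same regular homotopy classes of immersions into $S^3$ as into $\R^3$. Pinkall \cite{Pin85} showed that these correspond bijectively to the functions $\mu:H_1(K,\Z_2)\to\Z_4$ with $\mu(c+c')=\mu(c)+\mu(c')+2\,c\cdot c'$. Here $\mu$ counts the half twists of an embedded band, so a reflection replaces $\mu$ by $-\mu$. Such a function is determined by its value $\pm1$ on the one-sided curve $y=0$ and its value $0$ or $2$ on the meridian. The four classes therefore form two mirror pairs. Since $\varepsilon$ takes both values, it distinguishes the pairs.

By \eqref{eq:df}, the path $(F_1,F_{-1})$ is, up to a constant factor, a lift to $\SU\times\SU$ of the loop which defines $\varepsilon(f)$. It closes precisely when $F_1(ib)=1$.
\end{proof}

\section{The spectral genus}\label{sec:genus}
In this section we recall the definition of the spectral genus and find the restrictions which a Klein bottle places upon it. A \emph{polynomial Killing field} of a solution $u$ is a Laurent polynomial in $\lambda$,
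\[
\zeta(z,\lambda)=\begin{pmatrix}\delta&\beta\\ \gamma&-\delta\end{pmatrix}
=\sum_k\lambda^k\begin{pmatrix}\delta_k&\beta_k\\ \gamma_k&-\delta_k\end{pmatrix},
\]
whose coefficients are smooth in $z$ and which satisfies $d\zeta=[\zeta,\alpha_\lambda]$. Equivalently $\zeta=F_\lambda^{-1}\zeta(0,\lambda)F_\lambda$. In particular $\det\zeta$ and the zeros of $\zeta$ in $\lambda\in\C^\ast$ do not depend on $z$. We use the theorem of Pinkall and Sterling \cite{PS89} and of Hitchin \cite{Hit90} that every doubly periodic solution has a non-zero polynomial Killing field. The next two lemmas are well known, and we include proofs to fix our normalisations.

\begin{lemma}\label{lem:generator}
Let $\zeta$ be a non-zero polynomial Killing field with lowest power $\lambda^k$. Then for some constant $c\neq0$,
\begin{equation}\label{eq:lowest}
\delta_k=\beta_k=0,\qquad\gamma_k=-\tfrac c2e^u,\qquad\beta_{k+1}=\tfrac c2e^{-u},\qquad\delta_{k+1}=-c\,u_z .
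\end{equation}
Furthermore $u$ has exactly one polynomial Killing field with $k=-1$, $c=1$ and no zeros in $\C^\ast$, and all others are multiples of it by Laurent polynomials in $\lambda$.
\end{lemma}

\begin{proof}
In terms of the entries $\alpha_{ij}$ of \eqref{eq:alpha} we have
\[
d\delta=\beta\alpha_{21}-\gamma\alpha_{12},\qquad d\gamma=2\gamma\alpha_{11}-2\delta\alpha_{21}.
\]
The coefficients of $\lambda^{k-1}$ give $\beta_k=\delta_k=0$. The coefficient of $\lambda^kdz$ in the first equation gives $\beta_{k+1}=-e^{-2u}\gamma_k$. The lowest coefficient of $\det\zeta$ is therefore $e^{-2u}\gamma_k^2$, which must be constant. The coefficient of $\lambda^kdz$ in the second equation now gives $\delta_{k+1}$.

By \eqref{eq:lowest}, any other polynomial Killing field can be made to vanish to arbitrarily high order at $\lambda=0$ by subtracting multiples of $\zeta$. It is thus the product of $\zeta$ with a formal Laurent series, and comparing entries shows that this series is a rational function of $\lambda$. Dividing out the zeros of $\zeta$ and normalising, we obtain the remaining claims.
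\end{proof}

\begin{definition}
We call the normalised field of Lemma~\ref{lem:generator} the \emph{generator} of $u$. The \emph{spectral genus} $g$ is the highest power of $\lambda$ which occurs in it.
\end{definition}

This is the arithmetic genus of the spectral curve $\nu^2=-\det\zeta$. Since $\alpha_\lambda$ is skew-Hermitian for $|\lambda|=1$, polynomial Killing fields are preserved by
\[
\zeta\mapsto\zeta^\dagger,\qquad\zeta^\dagger(z,\lambda)=-\overline{\zeta(z,1/\bar\lambda)}^{\,T}.
\]

\begin{lemma}\label{lem:lowgenus}
We have $g=0$ if and only if $u$ is constant, and $g\leq1$ if and only if $u$ is invariant under a one-parameter group of translations.
\end{lemma}

\begin{proof}
Apply \eqref{eq:lowest} to the generator $\zeta$ and to $\zeta^\dagger$. This gives $\beta_0=\frac12e^{-u}$ and $\delta_0=-u_z$, and also $\beta_g=\frac{c}2e^u$ and $\delta_{g-1}=c\,u_{\bar z}$ for some constant $c$. If $g=0$ then $u$ is constant. If $g=1$ then $u_z+c\,u_{\bar z}=0$, and the real or imaginary part of this equation gives the invariance. Conversely, if a non-zero constant vector field $V$ annihilates $u$, then $\alpha_\lambda(V)$ is a polynomial Killing field and hence a multiple of $\zeta$. Thus $g\leq1$, and for constant $u$ the choice $V=\partial_z$ gives $g=0$.
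\end{proof}

\begin{theorem}\label{thm:odd}
Let $u$ define a minimal Klein bottle as in Lemma~\ref{lem:closing} and let $\zeta$ be its generator. Then
\begin{enumerate}
\item[(i)] The spectral genus is odd, $g=2n+1$.
\item[(ii)] The field $X=2\lambda^{-n}\zeta$ is skew-Hermitian for $|\lambda|=1$, and $\det X=R(\lambda+\lambda^{-1})$ for a real monic polynomial $R$ of degree $2n+1$ which is positive on $[-2,2]$.
\item[(iii)] If $g=1$ then $f$ is twisted and its image is congruent to some $\tau_{m,k}$.
\end{enumerate}
\end{theorem}

\begin{proof}
The polynomial Killing field
\[
\zeta^\tau(z,\lambda)=\bi^{-1}\zeta(\tau z,1/\lambda)\,\bi=-\zeta(\tau z,1/\lambda)^T
\]
has no zeros in $\C^\ast$ and has lowest power $\lambda^{-g}$. Hence $\zeta^\tau=c\lambda^{1-g}\zeta$ for a constant $c$. For $\lambda=\pm1$, equations \eqref{eq:closing} and \eqref{eq:glide} show that $F_\lambda\circ\tau$ equals $F_\lambda\bi^{-1}$ up to sign, so that $\zeta^\tau=\zeta$ at these two points. Therefore $c=1$ and $(-1)^{1-g}=1$, proving (i).

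It follows that $X(\tau z,\lambda)=-X(z,1/\lambda)^T$. So $\det X$ is a polynomial $R$ in $\lambda+\lambda^{-1}$, which by \eqref{eq:lowest} is monic of degree $2n+1$. It also follows that $X^\dagger(z,\lambda)=\overline{X(\tau z,\bar\lambda)}$. This field has no zeros in $\C^\ast$ and has the same lowest term as $X$, so $X^\dagger=X$. A non-zero element of $\mathfrak{su}(2)$ has positive determinant, and (ii) is proved.

If $g=1$ then $u$ is invariant in exactly one direction. This direction is preserved by $\tau$, so $u$ depends only on $x$ or only on $y$. Every non-constant solution of $u''=-2\sinh2u$ changes sign under translation by half of its minimal period, so $e^{-u}-e^u$ integrates to zero over any period. If $u=u(x)$ then \eqref{eq:alphapm} gives $F_{-1}(a)=1$, contrary to \eqref{eq:closing}. Hence $u=u(y)$, and \eqref{eq:alphapm} gives $\varepsilon(f)=F_1(ib)=1$. It also shows that $f$ maps the lines $x=\text{const}$ into great circles. Lawson \cite[\S7]{Law70} proved that the closed ruled minimal surfaces in $S^3$ are the great spheres and the $\tau_{m,k}$.
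\end{proof}

\section{Solutions with a given spectral curve}\label{sec:solutions}
We now reverse direction and construct solutions from the polynomial $R$, using the method of Symes \cite{BP94}. Throughout this section $R$ is a real monic polynomial of degree $2n+1$ which is positive on $[-2,2]$, and it is evaluated at
\[
t=\lambda+\lambda^{-1}.
\]

\begin{definition}
A \emph{symmetric potential} for $R$ is a matrix
\[
X_0=\begin{pmatrix}(\lambda-\lambda^{-1})\rho(t)&\lambda^{-n}v(\lambda)\\-\lambda^{n}v(\lambda^{-1})&-(\lambda-\lambda^{-1})\rho(t)\end{pmatrix}
\]
with no zeros in $\C^\ast$, where $\rho$ and $v$ are real polynomials with $\deg\rho\leq n-1$, $\deg v=2n+1$, $v(0)>0$ and
\begin{equation}\label{eq:factor}
v(\lambda)v(\lambda^{-1})=R(t)+(t^2-4)\rho(t)^2.
\end{equation}
\end{definition}

Thus $X_0$ is skew-Hermitian for $|\lambda|=1$ and $\det X_0=R$. The right hand side of \eqref{eq:factor} is monic of degree $2n+1$. Suppose that it is positive on $[-2,2]$. For each of its roots $t_j$ choose one solution $\lambda_j$ of $\lambda_j+\lambda_j^{-1}=t_j$, compatibly with complex conjugation. Then $\prod(-\lambda_j)$ is positive, because $\prod(-t_j)$ is, and \eqref{eq:factor} is solved by
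\begin{equation}\label{eq:v}
v(\lambda)=\Big(\prod_j(-\lambda_j)\Big)^{1/2}\prod_j\Big(1-\frac\lambda{\lambda_j}\Big).
\end{equation}
Taking $\rho=0$ and all $|\lambda_j|<1$ shows that symmetric potentials always exist.

Let $\Lambda^+$ be the group of smooth loops $S^1\to\mathrm{SL}(2,\C)$ which extend holomorphically to the unit disc and whose value at $\lambda=0$ is lower triangular with positive diagonal. By the Iwasawa decomposition \cite[Theorem~8.1.1]{PrS86}, every smooth loop in $\mathrm{SL}(2,\C)$ is uniquely the product of a loop in $\SU$ and an element of $\Lambda^+$, and the factors depend smoothly on the loop.

\begin{lemma}\label{lem:symes}
Let $X_0$ be a symmetric potential, put $\xi=\frac12\lambda^nX_0$ and let $\exp(z\xi)=FB$ be the Iwasawa decomposition. Then $F$ is the frame of a solution $u$ of spectral genus $2n+1$, with generator $\zeta=F^{-1}\xi F$. This solution is even in $y$. If $\rho=0$ then it is also even in $x$.
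\end{lemma}

\begin{proof}
We have $\zeta=B\xi B^{-1}$ and $F^{-1}dF=\zeta\,dz-dB\,B^{-1}$. Let $r$ be the upper left entry of $B$ at $\lambda=0$ and define $u$ by $e^{-u}=r^2v(0)$. The leading coefficient of $v$ is $1/v(0)$, by \eqref{eq:factor}. Hence the only negative power of $\lambda$ in $\zeta$ occurs in the lower left entry, with coefficient $\gamma_{-1}=-\frac12e^u$. From $\det\zeta=\frac14\lambda^{-1}+\cdots$ we obtain $\beta_0=\frac12e^{-u}$. Since $F^{-1}dF$ is skew-Hermitian on the unit circle, its off-diagonal entries are therefore those of \eqref{eq:alpha}, and its diagonal entries are imaginary and independent of $\lambda$. The $\lambda^{-1}$ part of the Maurer-Cartan equation shows that they too agree with \eqref{eq:alpha}. So $u$ is a solution with frame $F$.

As $\lambda^{-n}\zeta$ is skew-Hermitian on the unit circle, $\zeta$ is a Laurent polynomial with highest power $\lambda^{2n+1}$. It has no zeros in $\C^\ast$, so it is the generator.

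Conjugating the Fourier coefficients of a loop preserves the Iwasawa decomposition and takes $\exp(z\xi)$ to $\exp(\bar z\xi)$. Hence $r(\bar z)=r(z)$. If $\rho=0$ then $\bk\xi\bk^{-1}=-\xi$, and in the same way $r(-z)=r(z)$.
\end{proof}

The periods of these solutions are governed by the following data, which involve only $R$.

\begin{definition}
A \emph{multiplier} for $w\in\C$ is a pair $(C,S)$ of holomorphic functions of $\lambda\in\C^\ast$ which are real on the unit circle and satisfy
\begin{equation}\label{eq:multiplier}
C\pm iS\sqrt R=\exp\Big(\pm i\big(\tfrac w2+\lambda\eta(\lambda)\big)\lambda^n\sqrt R\Big)
\end{equation}
near $\lambda=0$, for some function $\eta$ which is holomorphic at $0$.
\end{definition}

Note that $C^2+RS^2=1$. Since $\lambda^{n+1}\sqrt R\to0$ as $\lambda\to0$, the germ $\eta$ is determined by $(C,S)$.

\begin{lemma}\label{lem:periodic}
If $(C,S)$ is a multiplier for $w$, then the solution defined by any symmetric potential $X_0$ has period $w$, and $F(w)=C+SX_0$.
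\end{lemma}

\begin{proof}
The loop $M=C+SX_0$ lies in $\SU$. Since $X_0^2=-R$, equation \eqref{eq:multiplier} says that $M=\exp((w+2\lambda\eta)\xi)$ near $\lambda=0$. Hence $B_w=M^{-1}\exp(w\xi)$ belongs to $\Lambda^+$, and it commutes with $\xi$. Now $\exp((z+w)\xi)=MF(z)\cdot B(z)B_w$, so $F(z+w)=MF(z)$.
\end{proof}

\begin{lemma}\label{lem:area}
Let $u$ be a solution with generator $\zeta$, and suppose that $X=2\lambda^{-n}\zeta$ is skew-Hermitian for $|\lambda|=1$ with $\det X=R$. Then for each period $w$ of $u$ we have $F(w)=C+SX(0,\lambda)$, where $(C,S)$ is a multiplier for $w$. If $w_1,w_2$ are positively oriented periods with germs $\eta_1,\eta_2$, then the area of $T=\C/(\Z w_1+\Z w_2)$ in either of the metrics $e^{\pm2u}|dz|^2$ is
\[
i\big(w_1\eta_2(0)-w_2\eta_1(0)\big).
\]
\end{lemma}

\begin{proof}
The generator is unique, so it has period $w$, and $F(w)$ commutes with $\xi=\zeta(0,\lambda)$. As $\xi$ has no zeros, $F(w)=C+SX(0,\lambda)$ with $C,S$ holomorphic on $\C^\ast$. They are real on the unit circle because $F(w)$ lies in $\SU$ there.

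The matrix $B=F^{-1}\exp(z\xi)$ satisfies $dB=(\zeta\,dz-\alpha_\lambda)B$. By \eqref{eq:lowest} the coefficient of this equation is a polynomial in $\lambda$, whose value at $\lambda=0$ is
\[
\begin{pmatrix}-\frac12du&0\\e^u\vartheta&\frac12du\end{pmatrix},\qquad
\vartheta=e^{-u}\gamma_0\,dz+\tfrac12e^{-2u}d\bar z .
\]
So $B$ is holomorphic at $\lambda=0$. Integrating, we see that $\vartheta$ is closed and that at $\lambda=0$ the matrix $B(w)$ is unipotent, with lower left entry $e^{u(0)}\int_0^w\vartheta$. Hence $\log B(w)$ is holomorphic and traceless near $\lambda=0$. It commutes with $\lambda\xi$, which does not vanish at $0$, so it equals $-2\eta\lambda\xi$ for a holomorphic germ $\eta$. This is \eqref{eq:multiplier}, and comparing lower left entries gives $\eta(0)=\int_0^w\vartheta$. The bilinear relation on $T$ now yields
\[
w_1\eta_2(0)-w_2\eta_1(0)=\int_Tdz\wedge\vartheta=-i\int_Te^{-2u}\,dx\,dy .
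\]
Finally, $e^{2u}$ and $e^{-2u}$ have the same integral over $T$, by \eqref{eq:sinh}.
\end{proof}

\section{Variation of the periods}\label{sec:periods}
In this section we obtain multipliers from abelian integrals and show that the relevant values of these integrals can be varied independently. Fix $n\geq1$ and let $\mathcal U\subset\R^{2n+3}$ be the set of $(e_0,\ldots,e_{2n},a,b)$ with $a,b>0$ and
\[
e_0<\cdots<e_{2n-2}<-2,\qquad 2<e_{2n-1}<e_{2n}.
\]
We put
\[
R(t)=\prod_{j=0}^{2n}(t-e_j),\qquad W(t)=(4-t^2)R(t),
\]
so that $R$ is positive on $[-2,2]$. The \emph{gaps} of either polynomial are the bounded components of the subset of $\R$ on which it is negative. There are $n$ gaps of $R$ and $n+1$ gaps of $W$. Among the latter are $(e_{2n-2},-2)$ and $(2,e_{2n-1})$.

Choose branches of $\sqrt R$ and $\sqrt W$ on the closed upper half plane and define there
\[
p(t)=\frac a4\int_{e_0}^t\frac{P\,dt}{\sqrt R},\qquad q(t)=\frac b4\int_{e_{2n}}^t\frac{Q\,dt}{\sqrt W}.
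\]
Here $P$ and $Q$ are the real monic polynomials of degrees $n$ and $n+1$ for which $dp$ integrates to zero over each gap of $R$, and $dq$ over each gap of $W$. A real polynomial satisfying such conditions has a root in every gap. This shows that $P$ and $Q$ exist, are unique and depend analytically on the parameters, and that all of their roots lie in the gaps. Since $W>0$ on the gaps of $R$, we conclude that
\begin{equation}\label{eq:coprime}
P\text{ has no root in common with }Q\text{ or with }W.
\end{equation}

The function $p$ is real where $R\geq0$ and has constant real part on each interval where $R\leq0$. The same holds for $q$ and $W$. Near $t=\infty$, termwise integration expresses $p$ as a constant plus the product of $\sqrt R$ with a real Laurent series in $t$. Since $p$ is real on $(e_{2n},\infty)$ and imaginary on $(-\infty,e_0)$, the constant is zero. Arguing likewise for $q$, we obtain convergent expansions
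\begin{equation}\label{eq:infinity}
\frac p{\sqrt R}=\frac a2\,t^{-n}+O(t^{-n-1}),\qquad
\frac q{\sqrt W}=-\frac b2\,t^{-n-1}+O(t^{-n-2}).
\end{equation}

\begin{lemma}\label{lem:multipliers}
Suppose that $p\in\pi\Z$ at all roots of $R$ and $q\in\pi\Z$ at all roots of $W$. Then
\[
\Big(\cos p,\ \frac{\sin p}{\sqrt R}\Big)\qquad\text{and}\qquad
\Big(\cos q,\ i(\lambda-\lambda^{-1})\frac{\sin q}{\sqrt W}\Big)
\]
are multipliers for $a$ and for $ib$ respectively.
\end{lemma}

\begin{proof}
The functions $\cos p$, $\sin p/\sqrt R$, $\cos q$ and $\sin q/\sqrt W$ are continuous on the closed upper half plane and real on $\R$. By reflection they are entire functions of $t$. The factor $\kappa=i(\lambda-\lambda^{-1})$ is real on the unit circle and satisfies $\kappa^2R=W$. Hence \eqref{eq:multiplier} holds with $\frac w2+\lambda\eta$ replaced by $\lambda^{-n}p/\sqrt R$ and by $\lambda^{-n}\kappa q/\sqrt W$ respectively. By \eqref{eq:infinity} these are holomorphic at $\lambda=0$, with values $a/2$ and $ib/2$.
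\end{proof}

Each of $p$ and $q$ takes equal values at the two ends of any of its gaps. In particular $q(e_{2n-2})=q(-2)$ and $q(e_{2n-1})=q(2)$. All of the values in Lemma~\ref{lem:multipliers} are therefore recorded by the \emph{period map} $\Pi:\mathcal U\to\R^{2n+3}$ with components
\[
p(e_2),p(e_4),\ldots,p(e_{2n}),\quad p(-2),\ p(2),\quad q(e_0),q(e_2),\ldots,q(e_{2n-2}),\quad q(2).
\]

\begin{theorem}\label{thm:periods}
The period map is a local diffeomorphism. Its image meets every coset of $2\pi\Z^{2n+3}$.
\end{theorem}

\begin{proof}
Take a vector in the kernel of $d\Pi$, and denote differentiation along it at fixed $t$ by a dot. Near a root $e$ of $R$ we have $p=p(e)+\phi\sqrt R$, where $\phi$ is analytic in $t$ and in the parameters, and $2\phi(e)R'(e)=aP(e)$. By assumption the number $p(e)$ has vanishing derivative. It follows that $A=\dot p\sqrt R$ is analytic at $e$, with
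\[
A(e)=\tfrac12\phi(e)\dot R(e)=-\tfrac a4\,\dot e\,P(e),
\]
and that $A$ is real on $\R$. By reflection and \eqref{eq:infinity}, $A$ is a polynomial of degree at most $n+1$. Since $\dot p(\pm2)=0$, we have $A(\pm2)=0$.

In the same way $\tilde A=\dot q\sqrt W$ is a polynomial of degree at most $n+2$, with $\tilde A(e)=-\frac b4\,\dot e\,Q(e)$ at each root $e$ of $W$. The roots $\pm2$ do not move, so $\tilde A(\pm2)=0$.

The polynomial $bAQ-a\tilde AP$ thus vanishes at all $2n+3$ roots of $W$. Its degree is at most $2n+2$, so it is zero. By \eqref{eq:coprime}, $A$ is then divisible by $(t^2-4)P$, which has degree $n+2$. Hence $A=0$ and $\tilde A=0$. The values of $A$ at the roots of $R$ give $\dot e_j=0$ for all $j$, and \eqref{eq:infinity} gives $\dot a=\dot b=0$. This proves the first claim.

Multiplying $a$ and $b$ by a positive number multiplies $\Pi$ by the same number. The image of $\Pi$ is therefore a non-empty open cone, and so contains balls of arbitrarily large radius.
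\end{proof}

\section{Existence of minimal Klein bottles}\label{sec:existence}
We can now state and prove the main theorem.

\begin{theorem}\label{thm:main}
Every immersion $h:K\to S^3$ of the Klein bottle is regularly homotopic to a minimal immersion. The spectral genera of the minimal immersions regularly homotopic to $h$ are precisely
\[
1,3,5,\ldots\ \text{ if $h$ is twisted,}\qquad 3,5,7,\ldots\ \text{ if $h$ is standard.}
\]
For each odd $g\geq3$ the regular homotopy class of $h$ contains a smooth family of minimal immersions of spectral genus $g$, parameterised by a ball of dimension $(g-3)/2$. The image of each member has finite symmetry group, and is congruent to the images of only finitely many other members.
\end{theorem}

\begin{proof}
Theorem~\ref{thm:odd} shows that no other spectral genera occur.

Suppose that the image of a minimal Klein bottle has infinite symmetry group. This group is compact, so some non-zero Killing field of $S^3$ is tangent to the image. It lifts to a non-zero conformal vector field on $\C$ which preserves $dx\,dy$. Such a field is constant, and it annih lates $u$. So $g=1$, by Lemma~\ref{lem:lowgenus}. This proves the claim about symmetry groups. It also shows that Lawson's Klein bottles have spectral genus one and so are twisted. By Lemma~\ref{lem:class} they and their mirror images account for $g=1$, and it remains to construct a family as in the statement for each $g=2n+1\geq3$ and each sign $\varepsilon$.

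By Theorem~\ref{thm:periods} there is a point of $\mathcal U$ at which the hypotheses of Lemma~\ref{lem:multipliers} hold and
\[
p(-2),\,p(2)\in\tfrac\pi2+2\pi\Z,\qquad\cos q(-2)=\cos q(2)=\varepsilon .
\]
Let $X_0$ be a symmetric potential for the corresponding $R$. By Lemmas~\ref{lem:symes} and~\ref{lem:periodic} it defines a solution $u$ of spectral genus $g$ which is even in $y$ and has periods $a$ and $ib$. In particular $u$ descends to $K_{a,b}$. Evaluating the multipliers at $\lambda=\pm1$ gives
\[
F_{\pm1}(ib)=\varepsilon,\qquad
F_1(a)=\frac{v(1)}{\sqrt{R(2)}}\,\bi,\qquad
F_{-1}(a)=\frac{(-1)^nv(-1)}{\sqrt{R(-2)}}\,\bi .
\]
Both fractions equal $\pm1$, by \eqref{eq:factor}, and we must arrange that they agree. The zeros of $\det X_0=R(\lambda+\lambda^{-1})$ are simple, so $X_0$ has no zeros whichever $\lambda_j$ we choose in \eqref{eq:v}. Take $\rho=0$. The number $\lambda_0$ belonging to the root $e_0<-2$ is negative, so replacing it by $1/\lambda_0$ changes the sign of $v(-1)$ but not that of $v(1)$. For one of the two choices, \eqref{eq:closing} holds. We obtain a minimal immersion $f:K_{a,b}\to S^3$, and $\varepsilon(f)=\varepsilon$ by Lemma~\ref{lem:class}.

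Now let $\rho$ range over a small ball about $0$ in the space of real polynomials of degree at most $n-2$, which has dimension $n-1=(g-3)/2$. The roots of the right hand side of \eqref{eq:factor} remain real and simple, so the $\lambda_j$ and $v$ extend smoothly to this ball. The signs of $v(\pm1)$ do not change. We thus obtain a smooth family of solutions $u_\rho$ and of minimal immersions $f_\rho:K_{a,b}\to S^3$. Distinct $\rho$ give distinct solutions, because a solution determines its generator. Moreover $\delta_0=0$ at $z=0$, since $\deg\rho\leq n-2$, so by \eqref{eq:lowest} the origin is a critical point of $u_\rho$.

Suppose that the images of $f_\rho$ and $f_{\rho'}$ are congruent. By Baire's theorem the congruence takes an open piece of one immersion onto an open piece of the other. The resulting local map $\sigma$ of $\C$ is conformal or anticonformal and preserves $dx\,dy$ up to sign. It is therefore a Euclidean isometry which permutes the two coordinate directions, and by analyticity $u_{\rho'}=u_\rho\circ\sigma$ on all of $\C$. Hence $\sigma(0)$ is a critical point of $u_\rho$ lying on a horizontal or vertical line about which $u_\rho$ is even.

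By Lemma~\ref{lem:lowgenus} the translations preserving $u_\rho$ form a discrete group, so modulo periods there are only finitely many such lines. If one of them contained infinitely many critical points modulo periods, then the Cauchy data of $u_\rho$ along it would be constant. Uniqueness in the Cauchy-Kovalevskaya theorem would make $u_\rho$ invariant in the direction of the line, again contradicting Lemma~\ref{lem:lowgenus}. So modulo periods there are finitely many possibilities for $\sigma$, and hence finitely many for $\rho'$.
\end{proof}

It is instructive to see how the construction produces only twisted bottles when $n=0$.

\begin{example}
Let $m,k$ be coprime positive integers with $m$ even, and put
\[
R=t+\frac mk+\frac km,\qquad v(\lambda)=\frac{k+m\lambda}{\sqrt{mk}},\qquad a=\pi\sqrt{mk}.
\]
Then $p=\frac a2\sqrt R$, so $p(2)=\frac\pi2(m+k)$ and $p(-2)=\frac\pi2|m-k|$. These are the data of $\tau_{m,k}$. Here the largest root of $W$, from which $q$ is integrated, is $t=2$. Hence $q(2)=0$ and $\varepsilon=\cos q(2)=1$. It is the two roots $e_{2n-1},e_{2n}$ to the right of $2$ which allow us to prescribe $q(2)$, and so to reach the standard Klein bottle.
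\end{example}

\section{The area of a standard minimal Klein bottle}\label{sec:area}
So far we have constructed particular minimal Klein bottles. We finish with an estimate which holds for all standard ones. For comparison, the Cauchy-Schwarz inequality gives
\[
\operatorname{Area}(\tau_{2,1})=\pi\int_0^{2\pi}\sqrt{4\cos^2y+\sin^2y}\;dy\leq\sqrt{10}\,\pi^2<10\pi .
\]
We shall use the inequality of Li and Yau \cite{LY82}: if some point of $S^3$ has $\ell$ preimages under a minimal immersion of a closed surface, then the area is at least $4\pi\ell$.

\begin{lemma}\label{lem:five}
Let $u$ be a solution which is even in $x$ and in $y$, has periods $2a$ and $ib$, and satisfies $F_{\pm1}(2a)=F_{\pm1}(ib)=-1$. Then some point of $S^3$ has at least five preimages in $T=\C/(2a\Z+ib\Z)$ under one of the maps $f$ and $N$.
\end{lemma}

\begin{proof}
As in \eqref{eq:glide}, we have $F_{\pm1}(\bar z)=\bi F_{\pm1}(z)\bi^{-1}$ and $F_{\pm1}(-\bar z)=\bj F_{\pm1}(z)\bj^{-1}$. Therefore
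\begin{equation}\label{eq:symmetry}
\begin{aligned}
f(\bar z)&=\bi f(z)\bi^{-1},&N(\bar z)&=-\bi N(z)\bi^{-1},\\
f(-\bar z)&=\bj f(z)\bj^{-1},&N(-\bar z)&=-\bj N(z)\bj^{-1}.
\end{aligned}
\end{equation}
The fixed set of $z\mapsto\bar z$ in $T$ consists of two \emph{horizontal} circles. On these $f$ takes values in the plane $\langle1,\bi\rangle$ and $N$ in $\langle\bj,\bk\rangle$. The fixed set of $z\mapsto-\bar z$ consists of two \emph{vertical} circles, on which $f$ takes values in $\langle1,\bj\rangle$ and $N$ in $\langle\bi,\bk\rangle$. So on each of the four circles, the immersions $f$ and $N$ cover great circles, say $m\geq1$ and $k\geq1$ times. The integrals of $e^u$ and $e^{-u}$ around the circle are then $2\pi m$ and $2\pi k$. By \eqref{eq:alphapm}, the monodromy of $F_1$ around a horizontal circle is $(-1)^{m+k}$, as is that of $F_{-1}$ around a vertical circle. Hence $m+k$ is odd, and at least three, on each of the four circles.

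Suppose that no point has five preimages under $f$ or under $N$. The degrees of one of these two maps on the horizontal circles have sum at least three. Exchanging $1$ with $\bk$ and $\bi$ with $\bj$ exchanges the roles of $f$ and $N$ in what follows, so we may assume that this map is $f$. Every point of the great circle $\Gamma=S^3\cap\langle1,\bi\rangle$ then has at least three preimages on the horizontal circles. By \eqref{eq:symmetry} any further preimages come in pairs, so there are none. Thus $f^{-1}(\Gamma)$ is the union of the horizontal circles.

A vertical circle meets the horizontal ones twice and meets $f^{-1}(\Gamma)$ exactly $2m$ times. It therefore has $m=1$ and $k\geq2$. So $N=\pm\bk$ at four or more of its points, and in particular at some point $z_0$ which is not on a horizontal circle.

We exclude such a point by an argument of Rad\'o type. Write $f=f_0+f_1\bi+f_2\bj+f_3\bk$ and $G=f_2+if_3$. The function $G$ vanishes exactly on the horizontal circles. There $f_y$ is a non-zero vector in $\langle\bj,\bk\rangle$, so $G_y\neq0$. Hence $G/\sin(2\pi y/b)$ is real analytic and nowhere zero on $T$. Let $\varphi$ be its argument, so that $d\varphi$ is a closed $1$-form on $T$.

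On the horizontal circles, $f_y$ is perpendicular to $N$ within $\langle\bj,\bk\rangle$ and $N$ turns with non-zero speed, so $\varphi_x\neq0$. Elsewhere, the minimal surface equation $\Delta G+2e^{2u}G=0$ gives
\[
\operatorname{div}\big(|G|^2\nabla\varphi\big)=0 .
\]
At a critical point of $\varphi$, the first non-constant term of its Taylor series is therefore a harmonic polynomial of degree at least two. So the zeros of $d\varphi$ are isolated and have negative index. The indices sum to $\chi(T)=0$, and thus $d\varphi$ has no zeros. But $N(z_0)=\pm\bk$ means that $f_3$ and $df_3$ both vanish at $z_0$. Since $G(z_0)\neq0$, this gives $d\varphi=0$ at $z_0$, a contradiction.
\end{proof}

\begin{theorem}\label{thm:area}
Every standard minimal immersion of the Klein bottle into $S^3$ has area at least $10\pi$. In particular its area is strictly greater than that of $\tau_{2,1}$.
\end{theorem}

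\begin{proof}
Describe the immersion as in Lemma~\ref{lem:closing} and let $R$ be the polynomial of Theorem~\ref{thm:odd}. Applying \eqref{eq:glide} twice and using \eqref{eq:closing} gives $F_{\pm1}(2a)=-1$, and Lemma~\ref{lem:class} gives $F_{\pm1}(ib)=-1$. By Lemma~\ref{lem:area} we obtain multipliers for $2a$ and for $ib$, both of which equal $(-1,0)$ at $\lambda=\pm1$.

Choose a symmetric potential for $R$ with $\rho=0$. By Lemmas~\ref{lem:symes} and~\ref{lem:periodic}, the resulting solution $\tilde u$ satisfies the hypotheses of Lemma~\ref{lem:five} and has the same multipliers as $u$. Lemma~\ref{lem:area} shows that $T$ has the same area in the three metrics $e^{2u}|dz|^2$ and $e^{\pm2\tilde u}|dz|^2$. By Lemma~\ref{lem:five} and the inequality of Li and Yau, this area is at least $20\pi$. Since $T$ is a double cover of $K_{a,b}$, the theorem follows.
\end{proof}

\end{document}
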